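\documentclass{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{algorithm,algorithmic}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ot}{\widetilde{O}}

\title{Sampling Linear Extensions\\(in Less than Quadratic Time)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We consider the classical problem of drawing a nearly uniform linear extension of a poset $P$ with $n$ elements. The $O(n^3\log n)$ bound of Bubley and Dyer (1999) stood until Haoran Wang (2026) lowered it to $O(n^2\log n)$. This is nearly optimal if $P$ is accessed through its comparability matrix. However, no better bound was known when $P$ is given by a sparse directed acyclic graph, even one of bounded degree.

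We break the quadratic barrier for sparse posets and for narrow posets. We use a version of the logarithmic barrier as the potential of a random point of the order polytope. It resembles the interval formulation of poset entropy, which Cardinal, Fiorini, Joret, Jungers and Munro used for sorting under partial information. For an input of size $m$ and total variation error $\varepsilon$, on a real RAM and up to factors polylogarithmic in $m/\varepsilon$, we obtain:
\begin{enumerate}
\item a sampler with expected running time $m^{3/2}$;
\item a sampler with expected running time $m+(n+w\cdot\min\{n,\log e(P)\})^{3/2}$, where $w$ is the width of $P$ and $e(P)$ is its number of linear extensions.
\end{enumerate}
\end{abstract}

\section{Introduction}

\paragraph*{Problem Definition}
A directed acyclic graph $D$ {\sl generates\/} the poset $P$ given by its reachability relation. The linear extensions of $P$ are the topological orders of $D$. We study the following task.\medskip

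{\it Given $D$ and $\varepsilon\in(0,1/2)$, output a random linear extension of $P$ whose distribution is within total variation distance $\varepsilon$ of the uniform one.}\medskip

We write $n$ for the number of elements, $w$ for the width of $P$, and $e(P)$ for its number of linear extensions. We let $m$ be the number of arcs of $D$ plus $2n$, which measures the size of the input. The notation $\Ot(\cdot)$ hides powers of $\log(m/\varepsilon)$, and $\log$ is the binary logarithm.

\paragraph*{Previous Results}
Polynomial-time samplers follow from the work of Dyer, Frieze and Kannan~\cite{DFK} on convex bodies, and from that of Karzanov and Khachiyan~\cite{KK91} on random adjacent transpositions. Bubley and Dyer~\cite{BD} reached $O(n^3\log(n/\varepsilon))$ time. Wilson~\cite{Wil} showed that adjacent transpositions can need order $n^3\log n$ steps, and Huber~\cite{H06} gave an exact sampler with expected time $O(n^3\log n)$.

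Very recently, Wang~\cite{Wang} proved that a random-to-random shuffle on linear extensions mixes in $O(n\log(n/\varepsilon))$ steps, which gives a sampler with running time $O(n^2\log(n/\varepsilon))$. An algorithm that probes the comparability matrix cannot do much better, since hiding one relation in an antichain changes the target distribution by $1/2$.

This obstacle disappears when $D$ is given by its list of arcs. Yet, to our knowledge, subquadratic samplers were known only for special classes, such as posets of height $2$ and bounded degree~\cite{H14}. It was open whether one exists for all graphs of bounded degree, or for all posets of bounded width.

\paragraph*{Contribution}
We answer both questions positively; see Table~\ref{tab}.

\begin{table}[h!]
\begin{center}
\begin{tabular}{|c|c|}
\hline
Sampler & Running time\\
\hline\hline
\cite{BD} & $O(n^3\log(n/\varepsilon))$\\ \hline
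\cite{Wang} & $O(n^2\log(n/\varepsilon))$\\
\hline\hline
{\bf Theorem~\ref{thm:main}} & $\Ot(m^{3/2})$\\ \hline
{\bf Theorem~\ref{thm:narrow}} & $\Ot\big(m+(n+w\cdot\min\{n,\log e(P)\})^{3/2}\big)$\\
\hline
\end{tabular}
\end{center}
\caption{\label{tab}The new bounds hold in expectation and include all preprocessing.}
\end{table}

\begin{itemize}
\item The time is $\Ot(n^{3/2})$ for every $D$ with $O(n)$ arcs, in particular for planar graphs and graphs of bounded degree. It is subquadratic whenever $m\le n^{4/3-c}$ for a constant $c>0$.
\item Apart from reading the input, the time is subquadratic whenever $w\le n^{1/3-c}$, and whenever $\log e(P)\le n^{2/3-c}$.
\item Unlike the samplers of~\cite{BD,Wang}, ours compute with real numbers. They give no improvement for posets that are both dense and wide.
\end{itemize}

\paragraph*{Outline and Key Ideas}
Kahn and Kim~\cite{KK95} introduced graph entropy into the problem of sorting under partial information. Cardinal et al.~\cite{CFJJM} read the entropy program as the maximization of a sum of logarithms of interval lengths. They also showed that this program need not be solved: a combinatorial skeleton, the greedy chain decomposition, retains enough of $P$. We use this decomposition, and their bound on the longest chain, in Section~\ref{sec:prune}.

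Our first step is to use a version of the logarithmic barrier, which resembles an entropy objective with an interval for each arc, as a potential on the order polytope (Section~\ref{sec:potential}). Its Hessian is a weighted Laplacian of $D$. Thus every arc acts as a spring whose stiffness is determined by the length of its interval. We begin with an easy distribution and slowly turn the potential off.

Our second step is to keep only the springs of a low-stretch spanning tree (Section~\ref{sec:chain}). In suitable coordinates along this tree, one coordinate can move many elements at once, while each constraint involves only $O(\log^2 n)$ coordinates. This lets us simulate a billiard in the order polytope in polylogarithmic time per event. The whole computation has $\Ot(m^{3/2})$ events (Section~\ref{sec:final}). Finally, in Section~\ref{sec:prune}, greedy chain decompositions remove superfluous arcs, and entropy bounds the number that remain.

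\paragraph*{Other Related Works}
Several of our tools are borrowed. Cooling schedules of square-root length are due to Lov\'asz and Vempala~\cite{LV06}, and cooling a logarithmic barrier to Lee and Vempala~\cite{LV18}. Harmonic billiards for truncated Gaussians come from Pakman and Paninski~\cite{PP}. The fast convergence of Hamiltonian motion with random durations is known in several forms~\cite{LW,EL,MSWW}, including with reflections~\cite{LPST}. Lemma~\ref{lem:billiard} is such a result, and we prove it only for completeness. Conditioning on a Gaussian observation is the proximal method of Lee, Shen and Tian~\cite{LST}. Updates along a low-stretch tree appear in the Laplacian solver of Kelner et al.~\cite{KOSZ}, and thresholds like those of Section~\ref{sec:complexity} in distributed monitoring~\cite{CMY}. Section~\ref{sec:prune} follows the recursive sparsification of C\'aceres et al.~\cite{CCMRT}.

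\section{Preliminaries}

\paragraph*{Complexity Measures}
We use a real RAM. It has unit-cost arithmetic, comparisons, square roots, $\exp$, $\ln$, trigonometric functions and their inverses, and uniform draws from $[0,1]$. It can also evaluate the standard Gaussian distribution function $\Phi$, whose density is denoted by $\varphi$. We put $W:=c_0m/\varepsilon$, where $c_0$ is a sufficiently large constant. Distances between distributions are in total variation. The elements of $P$ are numbered $1,\dots,n$ in a topological order, and $D$ has no parallel arcs.

\paragraph*{Entropy and the Order Polytope}
The {\sl order polytope\/} $O(P)$ consists of the points $x\in[0,1]^n$ with $x_u\le x_v$ for all arcs $uv$. Sorting the coordinates of a uniform point of $O(P)$ gives a uniform linear extension~\cite{Sta}.

Open intervals $I_v\subseteq(0,1)$ are {\sl consistent\/} with $P$ if $I_u$ lies to the left of $I_v$ whenever $u<_Pv$. Their product is then a box in $O(P)$. The entropy of $P$ is the minimum of $-\frac1n\sum_v\log|I_v|$ over consistent collections~\cite[Lemma 4]{CFJJM}.

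Now let $x$ be an interior point of $O(P)$. The intervals $(x_u,x_v)$, one for each arc, are consistent with the natural partial order on the arcs. Up to normalization, their entropy objective is $-\sum_{uv}\ln(x_v-x_u)$. This is the function that our potential imitates.

\paragraph*{Greedy Chain Decompositions}
Repeatedly removing a longest chain produces a {\sl greedy chain decomposition}. By Dilworth's theorem, each chain contains at least a fraction $1/w$ of the remaining elements, so there are at most $w\ln n+1$ chains. Each is found in linear time from a path of $D$ with the most uncovered vertices. Entropy gives the following bound on the first chain.

\begin{lemma}[{\cite[Lemmas 5 and 6, Theorem 2]{CFJJM}}]\label{lem:longest}
A longest chain of $P$ misses at most $2\ln2\cdot\log e(P)$ elements.
\end{lemma}

\paragraph*{Log-concave Distributions}
Marginals of log-concave functions are log-concave, by Pr\'ekopa's theorem (see~\cite{BL}). The {\sl Poincar\'e constant\/} of a random vector $X$ is the least $C_P$ such that $\Var f(X)\le C_P\,\E|\nabla f(X)|^2$ for all locally Lipschitz $f$. We use the following known facts.

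\begin{lemma}\label{lem:facts}
\begin{enumerate}[(i)]
\item {\rm\cite{BP,Fra,LV07}} If $S\ge0$ is log-concave with mean $g$, then $\Var S\le g^2$, $\Pr(S\ge tg)\le e^{1-t}$, and the density of $S$ is at most $6/g$ on $[0,g/2]$. A log-concave density on $\R^2$ with covariance $\Sigma$ is everywhere $O((\det\Sigma)^{-1/2})$.
\item {\rm\cite{BL}} If $X$ has density proportional to $e^{-U}$ on a convex body, where $U$ is $C^2$ and $\nabla^2U\succ0$, then $\Var f(X)\le\E\langle(\nabla^2U)^{-1}\nabla f,\nabla f\rangle$.
\item {\rm\cite{Mil}} If $X$ is log-concave, then $C_P=O(\sup_f\Var f(X))$, where $f$ ranges over $1$-Lipschitz functions.
\item {\rm\cite{CCSW}} If $Y$ is $X$ plus an independent standard Gaussian vector, then $\Var\E[f(X)\mid Y]\le\frac{C_P}{1+C_P}\Var f(X)$.
\end{enumerate}
\end{lemma}

For the bound $6/g$ in (i), let $s\le g/2$. The density is at most $2/g$ at one endpoint of $[s,g]$, and its maximum is at most $e$ times its value at the mean~\cite{Fra}. Part (iv) is the $\chi^2$ contraction of the proximal sampler, written as a bound on its quadratic form.

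\paragraph*{Low-stretch Trees}
Consider a connected multigraph with $m$ edges of positive lengths $\ell_e$. For a spanning tree $T$, let $d_T(e)$ be the length of the path of $T$ between the ends of $e$. Elkin, Emek, Spielman and Teng~\cite{EEST} compute, in $\Ot(m)$ time, a spanning tree with
\begin{equation}\label{eq:stretch}
\sum_e d_T(e)/\ell_e=\Ot(m).
\end{equation}

\section{Entropy as a Potential}\label{sec:potential}

\subsection{The Distributions}

Put $x_0:=0$. The polytope $O(P)$ is defined by $m$ inequalities: $x_v-x_u\ge0$ for each arc $uv$, and $x_v-x_0\ge0$ and $1+x_0-x_v\ge0$ for each element $v$. We regard them as the edges of a connected multigraph $G$ on $\{0,\dots,n\}$.

For each $v$, choose an in-neighbor $u$, or $u=0$ if there is none, and call the inequality $x_v-x_u\ge0$ the {\sl anchor\/} of $v$. Let $\eta:=W^{-3}$ and $x^\circ_v:=\eta v$. Tighten every anchor so that it holds with equality at $x^\circ$, and call the resulting polytope $K$. Let $s_e(x)$ be the slack of the inequality $e$, let $a_e$ be its gradient, and let $h(x)$ be the sum of the slacks of the $n$ anchors.

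On $K$ we have $0\le s_e\le1$. At $x^\circ$, every inequality other than an anchor has slack at least $\eta$. Moreover,
\begin{equation}\label{eq:K}
x^\circ+(1-\eta n)\,O(P)\subseteq K\subseteq O(P).
\end{equation}
Hence the uniform distributions on $K$ and $O(P)$ are within $\eta n^2\le1/W$ of each other.

Define
\[
J:=\lceil15\log W\rceil,\quad N:=m(J+1),\quad d:=n+N,\quad
\lambda_0:=\sqrt{2\ln(J+1)},\quad\Lambda:=\sqrt{2\ln N}.
\]
Since $c_0$ is large, $N\le W^2$. With $\rho_j:=2^j/\Lambda$, let
\[
F_\lambda(s):=\prod_{j=0}^J\Phi(\lambda+\rho_js),\qquad
U(x):=\theta h(x)-\sum_e\ln F_\lambda(s_e(x)).
\]
For $0<\theta\le W^{10}$ and $\lambda_0\le\lambda\le\Lambda$, let $\pi_{\theta,\lambda}$ be the distribution on $K$ with density proportional to $e^{-U}$. It is log-concave. Its {\sl scale\/} is $\sigma=\sigma(\lambda):=\chi(\lambda)^{-1/2}$, where $\chi(u):=u\varphi(u)$. The function $\chi$ decreases on $[1,\infty)$, and
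\[
1\le\sigma(\lambda_0)\le\sqrt{3(J+1)},\qquad\sigma(\Lambda)\le\sqrt{3N}.
\]

The next lemma shows that $-\ln F_\lambda(s)$ is at least as curved as a multiple of the entropy term $-\ln s$. We use $F_\lambda$ because each of its factors is the probability that a Gaussian variable satisfies a linear inequality. Write $\psi:=-\ln\Phi$.

\begin{lemma}\label{lem:curv}
For $u\ge1$ we have $\chi(u)\le\psi''(u)\le4\chi(u)$. For $0<s\le1$ we have
\[
0\le(\ln F_\lambda)'(s)\le\frac{J+1}{s},\qquad
-(\ln F_\lambda)''(s)\ge\frac1{20\Lambda^2\sigma^2\max\{s,2^{-J}\}^2}.
\]
\end{lemma}
\begin{proof}
With $r:=\varphi/\Phi$, we have $\psi'=-r$ and $\psi''(u)=r(u)(u+r(u))$. For $u\ge1$, the inequalities $\varphi(u)\le r(u)\le2\varphi(u)\le u$ give the first claim. The second follows from $t\,r(\lambda+t)\le2t\varphi(t)\le1$.

For the third, note that
\begin{equation}\label{eq:chi}
\chi(\lambda+t)\ge e^{-3/2}\chi(\lambda)\ge\chi(\lambda)/5\qquad(0\le t\le1/\Lambda).
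\end{equation}
Take the largest $j\le J$ with $2^js\le1$. Then $2^j\ge1/(2\max\{s,2^{-J}\})$, and the $j$th factor alone contributes $\rho_j^2\psi''(\lambda+\rho_js)\ge\rho_j^2\chi(\lambda)/5$.
\end{proof}

A box of consistent intervals shows that none of these distributions is too thin.

\begin{lemma}\label{lem:thick}
The covariance matrix of $\pi=\pi_{\theta,\lambda}$ is at least $W^{-30}I$. Consequently, the mean slacks $g_e:=\E_\pi s_e$ satisfy $g_e\ge W^{-15}\ge2^{-J}$.
\end{lemma}
\begin{proof}
The intervals $(\frac{v-1}n,\frac vn)$ are consistent with $P$. By~\eqref{eq:K}, $K$ contains a cube of side $1/(2n)$. Let $Y$ be uniform in this cube, let $X\sim\pi$ be independent of $Y$, and put $X':=(1-\tau)X+\tau Y$ with $\tau:=W^{-12}$.

Each of the $N$ factors $\Phi(\lambda+\rho_js_e)$ is positive and concave on $K$, and $0\le h\le n$. Therefore $e^{-U(X')}\ge(1-\tau)^Ne^{-\theta\tau n}e^{-U(X)}$. For fixed $Y$, the map $X\mapsto X'$ has Jacobian $(1-\tau)^n$. So the law of $X'$ is at most $(1-\tau)^{-d}e^{\theta\tau n}\pi\le2\pi$. For every unit vector $a$,
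\[
\Var\langle a,X\rangle\ge\tfrac12\Var\langle a,X'\rangle\ge\tfrac12\tau^2\Var\langle a,Y\rangle=\frac{\tau^2}{96n^2}\ge W^{-30}.
\]
The last claim follows from $|a_e|\ge1$ and Lemma~\ref{lem:facts}(i).
\end{proof}

\subsection{The Cooling Schedule}

We start from $\pi_0:=\pi_{\theta_0,\lambda_0}$, where $\theta_0:=W^{10}$.

\begin{lemma}\label{lem:start}
A distribution within $O(W^{-4})$ of $\pi_0$ can be sampled in expected time $\Ot(n)$.
\end{lemma}
\begin{proof}
Write $F:=F_{\lambda_0}$. From $1-\Phi(u)\le\frac12e^{-u^2/2}$ we get $1/2\le F\le1$ on $[0,\infty)$. The anchor slacks are affine coordinates on $\R^n$. Draw them independently, by rejection, with density proportional to $e^{-\theta_0t}F(t)$ on $[0,\infty)$. Call the resulting law $\nu$.

The density of $\pi_0$ with respect to $\nu$ is proportional to
\[
R(x):=1_K(x)\prod_{e\text{ not an anchor}}F(s_e(x))/F(s_e(x^\circ)).
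\]
On the support of $\nu$ we have $0\le x_v-x^\circ_v\le h(x)$, so $|s_e(x)-s_e(x^\circ)|\le h(x)$. In particular, $x\in K$ if $h(x)\le\eta/2$. Lemma~\ref{lem:curv} now gives
\[
1-2Nh/\eta\le R\le e^{Nh/\eta}.
\]
Under $\nu$, the function $h$ is a sum of $n$ independent variables with densities at most $2\theta_0e^{-\theta_0t}$. Hence $\E_\nu|R-1|=O(nN/(\eta\theta_0))=O(W^{-4})$.
\end{proof}

Let $\delta:=W^{-3}$ and $\gamma:=1/\ln(8/\delta)$. We define $\pi_1,\dots,\pi_S$ in two phases. First, keep $\lambda=\lambda_0$ and repeatedly multiply $\theta$ by $1-\gamma/\sqrt d$, until $\theta\le1/n$. Second, keep $\theta$ fixed and repeatedly increase $\lambda$ by
\[
\Delta(\lambda):=\frac{\gamma\,\sigma(\lambda)}{4\Lambda\sqrt N},
\]
shortening the last step so as to end at $\Lambda$. Let $U_i$ and $\sigma_i$ be the potential and the scale of $\pi_i$.

\begin{lemma}\label{lem:schedule}
We have $\sum_{i=1}^S\sigma_i=\Ot(\sqrt m)$. For each $i\ge1$, there is a set $A_i$ with $\pi_{i-1}(A_i)\ge1-\delta$ on which the density of $\pi_{i-1}$ is at most $22$ times that of $\pi_i$.
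\end{lemma}
\begin{proof}
The first phase has $\Ot(\sqrt m)$ steps, all of scale $\Ot(1)$. In the second phase $\Delta(\lambda)\le1/\Lambda$, so $\sigma_i\le\sqrt5\,\sigma_{i-1}$ by~\eqref{eq:chi}. The values of $\Delta$ add up to at most $\Lambda+1$, so the scales add up to $\Ot(\sqrt N)$. This proves the first claim.

Take expectations under $\pi_{i-1}$, and let $f:=U_i-U_{i-1}-\E(U_i-U_{i-1})$. We show below that
\begin{equation}\label{eq:mgf}
\E e^{\pm f/\gamma}\le8.
\end{equation}
This suffices. The set $A_i:=\{f\le1\}$ has probability at least $1-8e^{-1/\gamma}=1-\delta$. The ratio of the densities is $e^f\,\E e^{-f}$, which is at most $e\cdot8^\gamma\le22$ on $A_i$.

Consider a step of the first phase. Let $Z(\theta)$ be the normalizing constant of $\pi_{\theta,\lambda}$. It is the integral of $e^{-\theta h}$ over the convex body
\[
B:=\{(x,u):x\in K,\ 0\le u_{e,j}\le\Phi(\lambda+\rho_js_e(x))\}\subseteq\R^d.
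\]
Move the origin to $(x^\circ,0)$, so that $h$ is linear. Then $\theta^dZ(\theta)=\int_{\theta B}e^{-h}$, which is log-concave in $\theta$ by Pr\'ekopa's theorem. Thus $(\ln Z)''(\theta)\le d/\theta^2$. Now $\ln\E e^{\pm f/\gamma}$ is the remainder of the first-order Taylor expansion of $\ln Z$ at $\theta$, with increment $\pm\theta/\sqrt d$. It is at most $\frac12\cdot\frac{\theta^2}d\cdot\frac d{(\theta/2)^2}=2$, which gives~\eqref{eq:mgf}.

Consider a step of the second phase, from $\lambda$ to $\lambda+\Delta$. Index the pairs $(e,j)$ by $k$, and write $u_k:=\lambda+\rho_js_e(x)$ and $c_k:=\rho_ja_e$. Then
\[
H:=\nabla^2U_{i-1}=\sum_k\psi''(u_k)c_kc_k^\top,\qquad
\nabla f=\sum_k\big(\psi'(u_k+\Delta)-\psi'(u_k)\big)c_k.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:curv},
\[
\langle H^{-1}\nabla f,\nabla f\rangle\le\sum_k\frac{(4\Delta\chi(u_k))^2}{\chi(u_k)}\le16\Delta^2N\chi(\lambda)\le\gamma^2.
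\]
Let $M(t):=\E e^{\pm tf/\gamma}$. Lemma~\ref{lem:facts}(ii), applied to $e^{\pm tf/(2\gamma)}$, gives $M(t)-M(t/2)^2\le t^2M(t)/4$. We iterate this from $t=1$ and use $M(t)^{1/t}\to1$ as $t\to0$. The result is $M(1)\le\prod_{k\ge0}(1-4^{-k-1})^{-2^k}\le2$.
\end{proof}

\section{A Fast Markov Chain}\label{sec:chain}

In this section, $\pi=\pi_{\theta,\lambda}$ is fixed and has scale $\sigma$. We assume that we are given {\sl accurate\/} lengths $\ell_e$, meaning that $g_e/1000\le\ell_e\le1000\,g_e$ for all $e$. We construct a Markov chain for $\pi$ that has spectral gap $1/\Ot(1)$ and costs $\Ot(m\sigma)$ per step.

\subsection{Billiard Steps}\label{sec:billiard}

Let $Q=\{q\in\R^d:t_i(q)\ge0\text{ for all }i\}$ be a full-dimensional polyhedron, whose {\sl walls\/} $\{t_i=0\}$ are distinct hyperplanes. Let $\alpha_i:=\nabla t_i$. Let $\mu$ be the Gaussian distribution $N(b,I)$ conditioned on $Q$.

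A {\sl billiard step with center $b$\/} starts at a point $q\in Q$. It draws a velocity $p\sim N(0,I)$, and a duration with density $\frac12(1-t/4)$ on $[0,4]$. For this duration, the point follows the equation $q''=b-q$. When it hits wall $i$, its velocity $p$ is replaced by $p-2\langle\alpha_i,p\rangle\alpha_i/|\alpha_i|^2$. The step returns the final position. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:billiard}
Suppose that $q\sim\mu$.
\begin{enumerate}[(i)]
\item Almost surely, the motion has finitely many collisions in bounded time, each with a single wall. At all times, $(q,p)\sim\mu\otimes N(0,I)$.
\item The expected number of collisions with wall $i$ per unit time is $|\alpha_i|/\sqrt{2\pi}$ times the density of $t_i(q)$ at $0$. The same formula holds for a part of the wall, with the contribution of that part to the density.
\item The Markov operator $\mathcal B$ of a step is self-adjoint on $L^2(\mu)$, and $0\le\langle f,\mathcal Bf\rangle\le\frac9{10}\langle f,f\rangle$ whenever $\E_\mu f=0$.
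\end{enumerate}
\end{lemma}

\subsection{Tree Coordinates}

Let $T$ be a spanning tree of $G$ that satisfies~\eqref{eq:stretch} for the lengths $\ell_e$.

\begin{lemma}\label{lem:coords}
In $\Ot(m)$ time, we can compute linear coordinates $\xi$ on $\R^n$ such that
\begin{equation}\label{eq:norm}
\sigma^2|\xi|^2=\sum_{e\in T}\langle a_e,x\rangle^2/\ell_e^2.
\end{equation}
In these coordinates, the gradient $\alpha_e$ of each slack $s_e$ has $O(\log^2n)$ nonzero entries and satisfies $|\alpha_e|\le\sigma d_T(e)$. Converting between $x$ and $\xi$ takes $\Ot(n)$ time.
\end{lemma}
\begin{proof}
Root $T$ at $0$. For an edge $e\in T$ from a parent $u$ to its child $v$, put $\zeta_e:=(x_v-x_u)/\ell_e$. For $I\subseteq T$, let $\ell_I\in\R^T$ be the vector of lengths with the entries outside $I$ set to zero. Then $x_v=\langle\ell_I,\zeta\rangle$, where $I$ is the path from the root to $v$.

The heavy-path decomposition partitions the edges of $T$ into downward paths, so that every path from the root is a union of $O(\log n)$ initial segments of them. On each of these paths $L$, build a balanced binary tree of subpaths. Take the unit vector in the direction of $\ell_L$. For each split $I=I'\cup I''$ in the binary tree, also take a unit vector in the span of $\ell_{I'}$ and $\ell_{I''}$ that is orthogonal to $\ell_I$. Together, these vectors form an orthonormal (Haar) basis of $\R^T$.

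Let $\xi$ be the coefficient vector of $\zeta/\sigma$ in this basis, so that~\eqref{eq:norm} holds. If $I_0$ is an initial segment of $L$, then $\ell_{I_0}$ is orthogonal to the vector of a split whenever $I$ is contained in $I_0$ or disjoint from it. Only $O(\log n)$ splits remain. Thus each $x_v$, and hence each $s_e$, involves $O(\log^2n)$ coordinates. The coefficients are computed from prefix sums of the squared lengths. Finally, $|\alpha_e|^2/\sigma^2$ is the sum of the squared lengths on the tree path between the ends of $e$, which is at most $d_T(e)^2$.
\end{proof}

The curvature of the potential is used in the following lemma.

\begin{lemma}\label{lem:poincare}
If $x\sim\pi$, then $\xi$ has Poincar\'e constant $O(\log^3W)$.
\end{lemma}
\begin{proof}
Let $Y(x):=\max_e\max\{s_e(x),g_e\}/\ell_e$. By Lemmas~\ref{lem:curv} and~\ref{lem:thick},
\[
\nabla^2U(x)\succeq\frac1{20\Lambda^2\sigma^2Y(x)^2}\sum_{e\in T}\frac{a_ea_e^\top}{\ell_e^2}.
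\]
By~\eqref{eq:norm}, the Hessian of $U$ with respect to $\xi$ is at least $I/(20\Lambda^2Y^2)$. The lengths are accurate, so the tail bound of Lemma~\ref{lem:facts}(i) and a union bound give $\E Y^2=O(\log^2W)$. By Lemma~\ref{lem:facts}(ii), every $1$-Lipschitz function of $\xi$ has variance at most $20\Lambda^2\E Y^2=O(\log^3W)$. Lemma~\ref{lem:facts}(iii) concludes the proof.
\end{proof}

\subsection{The Core of the Algorithm}

Introduce one variable $z_{e,j}$ for each factor of the density, and write $q=(\xi,z)\in\R^d$. Let $Q$ be the polyhedron with the {\sl original\/} walls $s_e\ge0$ and the {\sl auxiliary\/} walls
\[
\lambda+\rho_js_e-z_{e,j}\ge0.
\]
Let $\bar\pi$ have density proportional to $e^{-\theta h-|z|^2/2}$ on $Q$. It is log-concave, and integrating out $z$ gives back $\pi$. Given $x$, the $z_{e,j}$ are independent truncated Gaussians. Each can be drawn by rejection with success probability at least $1/2$.

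\begin{algorithm}[h!]
\caption{One step of the chain, from $x\in K$}\label{alg:core}
\begin{algorithmic}[1]
\STATE draw $z$ from $\bar\pi$ conditioned on $x$, and let $\xi$ be the tree coordinates of $x$
\STATE let $y$ be $\xi$ plus a standard Gaussian vector
\STATE perform a billiard step in $Q$ from $(\xi,z)$, with center $b:=(y-\theta\nabla_\xi h,\,0)$
\RETURN the point $x$ corresponding to the final value of $\xi$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:gap}
Algorithm~\ref{alg:core} is reversible with respect to $\pi$. On functions of mean zero, its Markov operator has norm at most $1-\Omega(1/\log^3W)$.
\end{lemma}
\begin{proof}
Let $x\sim\pi$. Given $y$, the density of $(\xi,z)$ on $Q$ is proportional to $\exp(-\theta h-|\xi-y|^2/2-|z|^2/2)$. This is $N(b,I)$ conditioned on $Q$, so Lemma~\ref{lem:billiard} applies for every $y$. Hence the operator $\mathcal M$ of the algorithm is self-adjoint and positive semidefinite. For a function $f(x)$ of mean zero,
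\[
\langle f,\mathcal Mf\rangle\le\E\Big[\E[f\mid y]^2+\tfrac9{10}\Var(f\mid y)\Big]
=\Var f-\tfrac1{10}\E\Var(f\mid y).
\]
By Lemma~\ref{lem:facts}(iv), $\E\Var(f\mid y)\ge\Var f/(1+C_P)$, where $C_P$ is the Poincar\'e constant of $\xi$. Now apply Lemma~\ref{lem:poincare}.
\end{proof}

\subsection{Complexity}\label{sec:complexity}

Every wall of $Q$ involves at most $\kappa=\Ot(1)$ coordinates, so a collision changes few velocities. The difficulty is to find the next collision, because one coordinate may occur in many walls. We solve it by examining a wall only when one of its coordinates has moved appreciably. Let $\omega:=W^{-c}$ for a sufficiently large constant $c$.

\paragraph*{Data Structures}
Between the collisions that involve it, a coordinate $q_k$ is an explicit function of time of the form $b_k+A\cos t+B\sin t$. We store $A$ and $B$.

To {\sl inspect\/} wall $i$, we compute its slack $t_i$ and put $t_i^+:=\max\{t_i,\omega\}$. For each $k$ with $\alpha_{ik}\ne0$, we place two {\sl thresholds\/} at
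\[
q_k\pm\frac{t_i^+}{2\kappa|\alpha_{ik}|},
\]
replacing the previous thresholds of this wall. A wall is inspected at time $0$, and again whenever a coordinate reaches one of its thresholds. Between inspections, its slack stays within $t_i^+/2$ of the last inspected value. A wall is {\sl hot\/} if that value is at most $\omega$. Thus only hot walls can be hit, and a hot wall has slack at most $2\omega$.

Each coordinate keeps its upper and lower thresholds in two heaps. A global heap stores the next time at which each coordinate reaches a threshold, and the next time at which each hot wall is hit. These times are computed in closed form, assuming no further collision.

\paragraph*{Processing the Events}
We repeatedly take the earliest event from the global heap. An inspection costs $\Ot(1)$. At a collision, we update the at most $\kappa$ affected coordinates in $\Ot(1)$ time. We then recompute the hitting time of every hot wall, in $\Ot(1)$ time for each. This simulates the motion exactly.

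\begin{lemma}\label{lem:cost}
If $x\sim\pi$, then Algorithm~\ref{alg:core} runs in expected time $\Ot(m\sigma)$.
\end{lemma}
\begin{proof}
We bound the work needed to reach time $4$. Averaging Lemma~\ref{lem:billiard}(i) over $y$ shows that $(q,p)\sim\bar\pi\otimes N(0,I)$ at all times. The formula of Lemma~\ref{lem:billiard}(ii) can be averaged in the same way.

Let $\bar t_i$ be the mean of $t_i$ under $\bar\pi$. The original wall $e$ has mean slack $g_e$. Since $\E z_{e,j}\le0$, the auxiliary wall $(e,j)$ has mean slack at least $1+\rho_jg_e$, and its gradient has norm at most $1+\rho_j|\alpha_e|$. By Lemma~\ref{lem:coords}, the accuracy of the lengths, and~\eqref{eq:stretch},
\begin{equation}\label{eq:rate}
\sum_i\frac{|\alpha_i|}{\bar t_i}\le N+(J+2)\sum_e\frac{\sigma d_T(e)}{g_e}=\Ot(m\sigma).
\end{equation}
Note also that $\bar t_i\ge W^{-15}$, and that $\bar t_i$ and $|\alpha_i|$ are at most $W^{O(1)}$.

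{\it Collisions.} By Lemmas~\ref{lem:billiard}(ii) and~\ref{lem:facts}(i), wall $i$ is hit $O(|\alpha_i|/\bar t_i)$ times in expectation.

{\it Inspections.} Between consecutive inspections of wall $i$, the integral of $\sum_k|\alpha_{ik}p_k|$ is at least $t_i^+/(2\kappa)$. During this time, $\max\{t_i(q),\omega\}\le\frac32t_i^+$. So the number of inspections is at most
\[
1+3\kappa\int_0^4\frac{\sum_k|\alpha_{ik}p_k|}{\max\{t_i(q),\omega\}}\,dt.
\]
At each time, the numerator is independent of the denominator and has mean at most $\sqrt\kappa\,|\alpha_i|$. Lemma~\ref{lem:facts}(i) gives $\E[1/\max\{t_i,\omega\}]=O(\log W)/\bar t_i$. Hence wall $i$ is inspected $1+\Ot(|\alpha_i|/\bar t_i)$ times in expectation.

{\it Hot walls.} It remains to count the collisions with a wall $i$ that occur while another wall $i'$ is hot. We claim that $(t_i,t_{i'})$ has density at most $W^{O(1)}$ on $[0,2\omega]^2$, with an exponent independent of $c$. There are three cases.
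\begin{itemize}
\item One of the walls is auxiliary. Its variable $z_{e,j}$ occurs in no other wall, and has density at most $1$ given all other coordinates. The slack of the other wall has density at most $6W^{15}$ on $[0,2\omega]$.
\item Both walls are original and they are not parallel. Their gradients with respect to $x$ are independent integer vectors, so their Gram determinant is at least $1$. The claim follows from Lemmas~\ref{lem:thick} and~\ref{lem:facts}(i).
\item Both walls are original and they are parallel. Then they are the two bounds on one variable $x_v$. Their slacks add up to at least $1/2$, so they never lie in $[0,2\omega]^2$.
\end{itemize}
By Lemma~\ref{lem:billiard}(ii), the expected number of such collisions, summed over all pairs $i\ne i'$, is at most $W^{O(1)}\omega\le1$.

Adding up the three contributions and using~\eqref{eq:rate} proves the lemma.
\end{proof}

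\section{Putting the Sampler Together}\label{sec:final}

Algorithm~\ref{alg:main} moves $r$ points along the cooling schedule, where $r$ is even and is a sufficiently large multiple of $\lceil\log W\rceil$. The lengths used to move one point are estimated from the other points. This keeps them independent of the point being moved.

\begin{algorithm}[h!]
\caption{Sampling a linear extension}\label{alg:main}
\begin{algorithmic}[1]
\STATE draw $x^1,\dots,x^r$ independently, using Lemma~\ref{lem:start}
\FOR{$i=1,\dots,S$ and, for each $i$, for $k=1,\dots,r$}
\STATE for each $e$, let $\ell_e$ be the median of the values $s_e(x^{k'})$ with $k'\ne k$
\STATE compute a low-stretch tree and its coordinates, for the scale $\sigma_i$
\STATE apply $\Theta(\log^4W)$ steps of Algorithm~\ref{alg:core} for $\pi_i$ to $x^k$
\ENDFOR
\STATE accept each $x^k$ independently with probability $\frac12\exp(U_S(x^k)-1)$
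\RETURN the order of the coordinates of the first accepted point
\end{algorithmic}
\end{algorithm}

If no point is accepted, if an operation is undefined, or if the time limit set below is exceeded, we return the order $1,\dots,n$.

\begin{theorem}\label{thm:main}
Given a directed acyclic graph of size $m$, a linear extension within total variation distance $\varepsilon$ of uniform can be sampled in expected time $\Ot(m^{3/2})$.
\end{theorem}
\begin{proof}
Call one iteration of the loop an {\sl update}. First consider an {\sl ideal\/} update $(i,k)$. By this we mean that it starts with independent points, where $x^1,\dots,x^{k-1}$ have law $\pi_i$ and the others have law $\pi_{i-1}$. The update is {\sl regular\/} if its lengths are accurate for $\pi_i$ and $x^k\in A_i$.

Let $g_e$ be the mean slack under $\pi_i$. By Lemmas~\ref{lem:facts}(i) and~\ref{lem:schedule}, each $s_e(x^{k'})$ lies outside $[g_e/1000,1000\,g_e]$ with probability at most $\delta+22(6/1000+e^{-999})\le1/4$. By the Chernoff bound, the lengths are accurate with probability at least $1-\delta$. Thus the update is regular with probability at least $1-2\delta$.

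Fix values of the other points that give accurate lengths. The law of $x^k$ is still $\pi_{i-1}$, and its restriction to $A_i$ is at most $22\pi_i$. The steps of the chain preserve $\pi_i$, so they preserve this inequality. By Lemma~\ref{lem:cost}, the expected work on the regular event is $\Ot(m\sigma_i)$.

Conditioned on $A_i$, the law of $x^k$ has bounded $\chi^2$ divergence from $\pi_i$. By Lemma~\ref{lem:gap}, $\Theta(\log^4W)$ steps bring it within $\delta$ of $\pi_i$. Consequently, the points produced by an ideal update are within $O(\delta)$ of the product law required by the next one.

By Lemma~\ref{lem:start} and successive couplings, the actual run therefore agrees with a sequence of regular ideal updates, and ends with $r$ independent samples of $\pi_S$, outside an event $\mathcal F$ of probability $O(rS\delta)\le1/W$. Here we used $S\le\sum_i\sigma_i=\Ot(\sqrt m)$. The expected work outside $\mathcal F$ is at most
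\[
\mathcal T:=r\sum_{i=1}^S\Ot(m\sigma_i)=\Ot(m^{3/2}).
\]
Set the time limit to $W\mathcal T$. The expected running time is then $O(\mathcal T)$. By Markov's inequality, the limit is reached outside $\mathcal F$ with probability at most $1/W$.

It remains to check the acceptance step. At the end of the schedule we have $0\le\theta h\le1$, and the product of the $N$ Gaussian factors is at least $1-N(1-\Phi(\Lambda))\ge1/2$. Hence $0\le U_S\le1+\ln2$, and the acceptance probability lies in $[1/(2e),1]$. It is inversely proportional to the density of $\pi_S$, so an accepted sample is uniform in $K$. Some sample is accepted with probability at least $1-\delta$. By~\eqref{eq:K}, the output is within $O(1/W)\le\varepsilon$ of a uniform linear extension.
\end{proof}

\section{Reducing the Number of Arcs}\label{sec:prune}

The running time in Theorem~\ref{thm:main} depends on the graph chosen to generate $P$. A chain decomposition allows us to replace it by a small one.

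\begin{lemma}\label{lem:prune}
Given a graph that generates a poset, and a partition of the poset into chains $C_1,\dots,C_q$, we can compute in near-linear time a graph that generates the same poset and has at most $\sum_i|C_i|+2\sum_{i<j}\min\{|C_i|,|C_j|\}$ arcs.
\end{lemma}
\begin{proof}
Inside each chain, use exactly the arcs between consecutive elements. Among the arcs from $C_i$ to another chain $C_j$, delete $uv$ if there is another arc $u'v'$ with $u\le_Pu'$ and $v'\le_Pv$. This can be done by sorting, and it preserves reachability. The remaining arcs from $C_i$ to $C_j$ have distinct tails and distinct heads, so there are at most $\min\{|C_i|,|C_j|\}$ of them.
\end{proof}

\begin{theorem}\label{thm:narrow}
Given a directed acyclic graph of size $m$ that generates a poset $P$ of width $w$, a linear extension within total variation distance $\varepsilon$ of uniform can be sampled in expected time
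\[
\Ot\big(m+(n+w\cdot\min\{n,\log e(P)\})^{3/2}\big).
\]
\end{theorem}
\begin{proof}
Let $A$ be a longest chain, and let $k:=n-|A|$. By Lemma~\ref{lem:longest}, $k=O(\min\{n,\log e(P)\})$. For an interval $I$ of the topological order, let $k_I:=|I\setminus A|$. A path between two elements of $I$ stays in $I$, so $D[I]$ generates $P[I]$.

We recursively compute a generating graph and a greedy chain decomposition of $P[I]$. First solve the two halves of $I$. Take the two resulting graphs, and add the arcs of $D$ from the first half to the second. Apply Lemma~\ref{lem:prune} with the $q=O(w\log n)$ chains of the two halves. Then compute a greedy chain decomposition of $P[I]$ from the pruned graph.

The first chain of each half is a longest chain of that half. So these two chains together miss at most $k_I$ elements, and the sum of the minima in Lemma~\ref{lem:prune} is at most $|I|+qk_I$. The pruned graph thus has size $\Ot(|I|+wk_I)$, and its decomposition takes $\Ot(w(|I|+wk_I))$ time.

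Each arc of $D$ is added at one node of the recursion, so the total time is $\Ot(m+w(n+wk))$. Since $w\le k+1$, we have $w^2\le n+wk$, and the time is $\Ot(m+(n+wk)^{3/2})$. Finally, apply Theorem~\ref{thm:main} to the resulting graph, which has size $\Ot(n+wk)$.
\end{proof}

\section*{A Final Remark}

Two questions remain. The first is whether $\Ot(m)$ time is possible; our extra factor $\sqrt m$ comes from the cooling schedule. The second is whether the same bounds hold on a word RAM. Our simulation uses exact collision times, and we have not analyzed the effect of rounding them.

\appendix
\section{The Spectral Gap of a Billiard Step}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:billiard}]
Parts (i) and (ii) follow from the standard construction of billiard flows~\cite[Chapter 6]{CFS}, which we recall. The free motion preserves Lebesgue measure and the density $\varrho(q,p)$ of $\mu\otimes N(0,I)$. On the states leaving a wall, consider the finite measure $\mathfrak m:=\varrho\,|\langle p,\mathbf n\rangle|\,dS\,dp$, where $\mathbf n$ is the unit normal and $dS$ is surface area.

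If a state is described by its last collision and the time elapsed since, then $\mu\otimes N(0,I)$ becomes $\mathfrak m\times dt$. Reflections preserve $\varrho$ and $|\langle p,\mathbf n\rangle|$, so the map from one collision to the next preserves $\mathfrak m$. States that are tangent to a wall or lie on two walls form a null set. By Poincar\'e recurrence, almost every infinite sequence of collisions takes infinite time. This gives (i), and shows that all collisions are almost surely transversal. The collision rate is $\mathfrak m$, and integrating out $p$ gives (ii).

We first prove (iii) for a smooth motion $q''=-\nabla V(q)$, where $V$ is $C^2$ and $\nabla^2V\succeq I$. Let $\nu$ have density proportional to $e^{-V}$. The flow acts on $L^2(\nu\otimes N(0,I))$ as a unitary group $(G_t)$ with generator $A$. Put
\[
M:=\int_{-4}^4\tfrac14\big(1-\tfrac{|t|}4\big)G_t\,dt.
\]
The Fourier transform of this density takes values in $[0,1]$, so $0\preceq M\preceq I$. Changing the sign of $p$ reverses time. Hence, on functions of $q$, the operator of a step has the same bilinear form as $M$.

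Let $u\in C_c^\infty(\R^d)$, and define
\[
f:=\langle\nabla V,\nabla u\rangle-\operatorname{tr}\nabla^2u,\qquad
g:=p^\top(\nabla^2u)\,p-\operatorname{tr}\nabla^2u.
\]
Such functions $f$ are dense among the functions of mean zero in $L^2(\nu)$~\cite{CFM}. Normalize so that $\|f\|=1$. We have $A^2u=g-f$ and $\langle f,g\rangle=0$. Bochner's identity
\[
\|f\|^2=\E\|\nabla^2u\|_{\rm HS}^2+\E\langle\nabla^2V\,\nabla u,\nabla u\rangle
\]
gives $\|g\|^2=2\,\E\|\nabla^2u\|_{\rm HS}^2\le2$. Also $\Var u\le\E|\nabla u|^2=\langle u-\E u,f\rangle$, so $\|u-\E u\|\le1$. Integrating by parts twice in time, we get
\[
\|M(f-g)\|=\tfrac1{16}\|(G_4+G_{-4}-2I)(u-\E u)\|\le\tfrac14.
\]
Let $\beta:=\langle f,Mf\rangle$. Then $\|Mf-\beta f\|^2\le\beta-\beta^2$, and therefore
\[
\beta\le\tfrac14+\langle Mf,g\rangle=\tfrac14+\langle Mf-\beta f,g\rangle\le\tfrac14+\sqrt{2\beta(1-\beta)}.
\]
This forces $\beta\le9/10$, as required.

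Now take $V_k(q):=|q-b|^2/2+k\sum_i\max\{0,-t_i(q)\}^3$. As $k\to\infty$, the measures $\nu_k$ converge to $\mu$ in total variation. Inside $Q$, the smooth motion is the free motion. Near a transversal collision with a single wall, only one penalty term is active, and its force is normal to that wall. The excursion outside $Q$ lasts $O(k^{-1/3})$ time units, during which the remaining force is bounded. So the excursion reverses the normal velocity and preserves the tangential velocity, both up to $o(1)$.

By induction on the collisions, the smooth trajectory converges in position to the billiard trajectory, for almost every initial state. By dominated convergence, the bilinear forms converge on bounded continuous functions. Symmetry and both inequalities pass to the limit, and they extend to $L^2(\mu)$ by density.
\end{proof}

\end{document}
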